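# Single-center Anderson localization and Poisson statistics of Schrödinger eigenstates under checkerboard disorder

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the bottom of the spectrum of a Schrödinger operator on the unit torus in dimension $d\ge2$. The potential takes one of two values, independently on the cells of a mesh of width $\varepsilon$, and has amplitude of order $\varepsilon^{-2}$. Each of the lowermost eigenstates is shown to occupy a single ball of explicit radius and to decay outside it exponentially in units of $\varepsilon$, at a rate independent of $\varepsilon$. On an explicit scale, the lowermost eigenvalues converge to a Poisson process. The proofs rest on a ratio limit theorem for the Lifshitz tail, obtained by shifting and resampling small parts of the potential.

## 1. Introduction

Disorder can trap the low-energy states of a Schrödinger operator $\mathcal H=-\Delta+V$. A quantitative description on a bounded domain should say how many regions an eigenstate occupies, how large they are, and how fast the state decays away from them. Altmann, Henning and Peterseim [AHP20] addressed these questions for potentials that switch between two values $\alpha<\beta$ on a small scale $\varepsilon$, with $\beta\gtrsim\varepsilon^{-2}$. They bound the relative energy norm of the ground state outside $K$ balls of radius $\varepsilon k^2$ by $e^{-ck}$, where $c$ depends logarithmically on $\varepsilon$. The number $K$ is tied to a spectral gap. They estimate it by a negative power of $\varepsilon$ for two structured random models. It is not estimated for the i.i.d. checkerboard, which is their opening example.

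We treat the checkerboard on the unit torus $D$ in dimension $d\ge2$. Each cell carries the value $\alpha$ with probability $p=e^{-\nu}$ and the value $\beta=\alpha+b\varepsilon^{-2}$ otherwise, where $p\in(0,1)$ and $b>0$ are arbitrary but fixed. Let $\mu$ be the first Dirichlet eigenvalue of the unit ball, and define $R_\varepsilon$ and $\sigma_\varepsilon$ by
$$\nu|B_{R_\varepsilon}|=d\log(1/\varepsilon),\qquad \sigma_\varepsilon=\frac{2\mu}{d^2(\varepsilon R_\varepsilon)^2\log(1/\varepsilon)}. \tag{1.1}$$
Our main result, Theorem 5.3, shows that $K=1$. For every fixed $k$, with probability tending to one, the eigenstate $u_k$ has a center $z_k$ such that
$$|||u_k|||_{D\setminus B(z_k,\,\varepsilon(r_\varepsilon+r))}\le Ce^{-cr}\,|||u_k|||_D\qquad\text{for all } r\ge0. \tag{1.2}$$
Here $|||v|||_A^2=\int_A(|\nabla v|^2+Vv^2)$, the radius satisfies $r_\varepsilon=(1+o(1))R_\varepsilon$, and $c,C$ do not depend on $\varepsilon$. Theorem 5.1 gives the joint limit law of the lowermost eigenvalues $E^1,E^2,\dots$. In particular, there are deterministic numbers $E_\varepsilon$ with
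$$\mathbb P(E^1>E_\varepsilon+s\sigma_\varepsilon)\to \exp(-e^{s})\quad(s\in\mathbb R),\qquad \mathbb P(E^2-E^1>s\sigma_\varepsilon)\to e^{-s}\quad(s\ge0). \tag{1.3}$$

The proof has three main steps. The first two concern the distribution function $F$ of the ground state energy on a much smaller torus, where a low eigenvalue is rare and is caused by one nearly empty ball (Section 2). In Section 3 we move the boundary of this ball by shifting a thin column of cells. The change in probability is explicit, and a Rellich identity gives the mean change in energy. This determines the slope of $\log F$ over windows that exceed the eigenvalue spacing by a logarithmic factor.

The second step, in Section 4, passes to the scale of the spacing itself. We find many cells whose effects on the energy are tiny, almost equal and almost additive. Conditionally on the other cells, the energy is then close to an affine function of a binomial variable. This rules out oscillations of the slope.

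The third step, in Section 5, returns to the large torus. The Poisson limit follows by comparison with independent boxes. It separates the eigenvalues, and a weighted energy estimate turns this separation into (1.2).

We now compare with earlier work. Localization at the spectral edge for Bernoulli potentials in the full space is due to Bourgain and Kenig [BK05]; see also [GK13], and [LLZ26] for the lattice in all dimensions. These results do not give the law of the eigenvalues. The classical route to Poisson statistics [Min96] needs a regular single-site distribution. Biskup and König [BiK16] obtained edge statistics for potentials with doubly exponential tails, and our reduction to independent boxes is of the same type as theirs. For Bernoulli potentials, Han [Han26] proved Poisson statistics inside the spectrum on the one-dimensional lattice.

The closest results concern random obstacles. The description of low eigenvalues by nearly spherical clearings, through coarse graining and the Faber–Krahn inequality, is developed in [Szn98]. For hard Bernoulli obstacles on $\mathbb Z^d$, Ding and Xu [DX20] localized the surviving random walk in one ball of radius $R_\varepsilon$, and posed the scaling limit of the extremal eigenvalues as an open question. Ding, Fukushima, Sun and Xu [DFSX21] showed that the bulk of this ball is free of obstacles and identified the profile of the walk. Sections 2.2 and 3.1 adapt ideas from these works. For hard Poisson obstacles, Sznitman [Szn23] proved a lower bound on the gap of the order corresponding to $\sigma_\varepsilon$. He expects this order to be correct and asks about soft obstacles. Our column shift is a lattice substitute for his dilation of the Poisson cloud, and our free cells are related to the free sites of [BK05].

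For the checkerboard, (1.3) answers the analogues of these questions. To our knowledge, no limit law for the lowest eigenvalues of a Bernoulli potential was known in dimension $d\ge2$.

## 2. Schrödinger Eigenvalue Problem

This section fixes the model and describes configurations with an unusually small ground state energy. The constants $c,C$, and those hidden in $\lesssim$ and $\asymp$, depend only on $d,p,b$. We write $\|\cdot\|_A$ for the norm of $L^2(A)$, $(\cdot,\cdot)$ for the $L^2$ inner product, and $B(z,r)$ for the open Euclidean ball.

### 2.1. Model problem

**Assumption 2.1.** We have $d\ge2$, $D=\mathbb R^d/\mathbb Z^d$ and $\varepsilon^{-1}=N\in\mathbb N$. Independently on each cell of the Cartesian mesh of width $\varepsilon$, the potential equals $\alpha\ge0$ with probability $p=e^{-\nu}$ and $\beta=\alpha+b\varepsilon^{-2}$ otherwise. The numbers $p\in(0,1)$ and $b>0$ are fixed.

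We subtract $\alpha$ and rescale the cells to unit size. On the torus $\mathbb T_\Lambda=\mathbb R^d/\Lambda\mathbb Z^d$ with cells $q_j=j+[0,1)^d$, let from now on
$$V=b\sum_j\omega_j\mathbf 1_{q_j},\qquad H=-\Delta+V,\qquad \mathcal E(v)=\|\nabla v\|^2+(Vv,v).$$
The $\omega_j\in\{0,1\}$ are independent with $\mathbb P(\omega_j=0)=p$. Cells with $\omega_j=1$ are *obstacles*, and the others are *empty*. For $\Lambda=N$ the eigenvalues of $H$ are $\lambda_k=\varepsilon^2(E^k-\alpha)$. We write $\lambda$ for the lowest eigenvalue and $\phi>0$ for its normalized eigenfunction, and we set
$$\phi_j=\|\phi\|_{q_j},\qquad F(t)=\mathbb P(\lambda\le t),\qquad \mathbb P_t=\mathbb P(\,\cdot\mid\lambda\le t).$$

Until the end of Section 4, $R$ tends to infinity and $R^{d+1}\le\Lambda\le R^{d+6}$. We put
$$L=\log R,\quad g=R^{-d/2-1},\quad \gamma=\frac{2\mu}{dR^2|B_R|},\quad \sigma=\frac\gamma\nu\asymp g^2,\quad \kappa=\frac1{25d},\quad R_+=R+R^{1-\kappa}. \tag{2.1}$$
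The symbol $\operatorname{plog}$ stands for a factor bounded by a power of $L$. An energy $t=\mu R^{-2}+O(R^{-3})$ is called *admissible*. Adding $\pm\sigma\operatorname{plog}$ preserves admissibility because $d\ge2$. All asymptotic statements are uniform in $\Lambda$ and in admissible $t$ with a fixed implied constant.

Let $\mu_2>\mu$ be the second Dirichlet eigenvalue of the unit ball. Let $\Psi$ be the normalized Dirichlet ground state of $B(z,R)$, extended by zero. By Rellich's identity, $|\nabla\Psi|^2=\gamma$ on $\partial B(z,R)$.

We use the following standard facts. By Harnack's inequality and interior gradient estimates [GT01], we have $\phi\asymp\phi_j$ and $|\nabla\phi|\lesssim\phi_j$ on $\overline{q_j}$, and $\phi_i\le C_0\phi_j$ for touching cells. If $\lambda\lesssim R^{-2}$, Harnack's inequality also holds with a uniform constant on every scale $\rho\le R$ in empty regions. In that case the heat kernel bound at time $R^2$ gives $\|\phi\|_\infty\lesssim R^{-d/2}$. Finally, for an eigenpair $(\lambda_k,u)$, a Lipschitz function $\varphi$ and $w=e^\varphi u$, Agmon's identity [Agm82] reads
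$$\mathcal E(w)=\lambda_k\|w\|^2+\|w\nabla\varphi\|^2. \tag{2.2}$$

An *$r$-partition* is a product partition of the torus into boxes made of cells, with side lengths between $r$ and $2r$. Let $\mathcal A_\rho=\mathcal A_\rho(\omega)$ be the union of all $q_j$ such that $\omega_i=1$ for some $i$ with $|i-j|_\infty\le\rho$. We identify cells with their indices.

**Lemma 2.2.** *On every torus of side at least $8R$, all $v\in H^1$ and $1\le\rho\le R$ satisfy*
$$\|v\|^2_{\mathcal A_\rho}\lesssim\rho^{d+2}\mathcal E(v). \tag{2.3}$$
*If $\lambda\gtrsim R^{-2}$, then for all measurable sets $A$ and all cells $q_j$,*
$$\|v\|_A^2\lesssim R|A|^{1/d}\mathcal E(v),\qquad \|v\|_{q_j}^2\lesssim L^2\mathcal E(v). \tag{2.4}$$

The proof is in Appendix A.

### 2.2. Confinement to a ball

We call $z\in\mathbb Z^d$ a *center* of $\omega$ if
$$\|v\|^2_{\mathbb T_\Lambda\setminus B(z,R)}\le R^{2-4\kappa}\mathcal E(v)\qquad\text{for all } v\in H^1(\mathbb T_\Lambda). \tag{2.5}$$
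A center of $\omega$ is also a center of every $\omega'\ge\omega$. A configuration is *confined* if it has a center and $\lambda$ is at most an admissible energy.

We need the quantitative Faber–Krahn inequality [BDV15]. If $\Omega\subset\mathbb R^d$ is open and $|\Omega|=|B_r|<\infty$, then the first Dirichlet eigenvalue of $-\Delta$ on $\Omega$ is at least
$$\mu r^{-2}\Big(1+c\inf_x\frac{|\Omega\,\triangle\, B(x,r)|^2}{|\Omega|^2}\Big). \tag{2.6}$$

**Lemma 2.3.** *For admissible $t$ we have $\log F(t)=-(1+o(1))\nu|B_R|$. The probability that $\lambda\le t$ and $\omega$ has no center is $o(F(t))$. This bound, with the same $F$, persists if $\omega$ is drawn with parameter $p+O(R^{-1/2})$.*

*Proof.* An empty ball of radius $(\mu/t)^{1/2}=R+O(1)$ forces $\lambda\le t$. Hence $F(t)\ge\exp(-\nu|B_R|-CR^{d-1})$.

Let $U$ be the union of the empty boxes of an $r$-partition with $r=\lceil R^{1/(d+2)}\rceil$, so that $r^d\ge R^{1/2}$. If $|U|\ge m$, some family of at most $m/r^d+1$ boxes with total volume at least $m$ is empty. For $m\asymp R^d$ a union bound gives
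$$\mathbb P(|U|\ge m)\le\exp(-\nu m+CR^{d-1/2}L). \tag{2.7}$$
Thus $|U|>(1+R^{-1/3})|B_R|$ has probability $o(F(t))$, also for the perturbed parameter.

Assume now that $|U|\le(1+R^{-1/3})|B_R|$ and $\lambda\le t$. By (2.3), $\|v\|^2_{U^c}\lesssim R\,\mathcal E(v)$ for all $v$. With $\tau=R^{-d/2-1/3}$ and $\Omega=\{\phi>\tau\}$ this gives
$$|\Omega\setminus U|\lesssim\tau^{-2}R^{-1}=R^{d-1/3},\qquad \|\min(\phi,\tau)\|^2\lesssim\tau^2|U|+R^{-1}\lesssim R^{-2/3}.$$
The test function $(\phi-\tau)_+$ shows that the first Dirichlet eigenvalue of $-\Delta$ on $\Omega$ is at most $(1+CR^{-1/3})\lambda$. By Harnack's inequality, $\Omega$ meets at most $C\tau^{-2}<\Lambda$ cells. It therefore misses a layer of cells in each direction and can be regarded as a subset of $\mathbb R^d$. Since $|\Omega|\le(1+CR^{-1/3})|B_R|$, inequality (2.6) yields
$$\lambda\gtrsim R^{-2},\qquad |\Omega|\ge(1-CR^{-1/3})|B_R|,\qquad |\Omega\,\triangle\,B(z,R)|\lesssim R^{d-1/6}$$
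for some $z\in\mathbb Z^d$. In particular $|U|\ge(1-CR^{-1/3})|B_R|$, and (2.7) gives the upper bound on $F$. Moreover, $|U\setminus B(z,R)|\lesssim R^{d-1/6}$. By (2.4), the left side of (2.5) is then at most $C(R+R^{2-1/(6d)})\mathcal E(v)$. Hence $z$ is a center. ∎

**Lemma 2.4.** *If $z$ is a center, then for all $v\in H^1$,*
$$R^2\mathcal E(v)\ge(\mu_2-CR^{-\kappa})\|v\|^2-(\mu_2-\mu)(v,\Psi)^2. \tag{2.8}$$
*If in addition $\lambda\le t$ with $t$ admissible, then*
$$\|\phi-\Psi\|^2\lesssim R^{-\kappa},\qquad R\|\nabla(\phi-\Psi)\|=o(1), \tag{2.9}$$
$$\|\phi\|_{H^1(\mathbb T_\Lambda\setminus B(z,R_+))}\le e^{-cR^\kappa},\qquad \lambda\int\phi\lesssim R^{d-1}g. \tag{2.10}$$

*Proof.* For (2.8) we may assume $\|v\|=1$ and $R^2\mathcal E(v)\le\mu_2$. Let $\xi$ be the radial cut-off that decreases linearly from $1$ at radius $R$ to $0$ at radius $R_+$. By (2.5),
$$\|v-\xi v\|\lesssim R^{-2\kappa},\qquad \|\nabla(\xi v)\|\le(1+R^{-\kappa})\mathcal E(v)^{1/2}.$$
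We expand $\xi v$ in the Dirichlet eigenfunctions of $B(z,R_+)$. The first of these is within $CR^{-\kappa}$ of $\Psi$ in $L^2$, and (2.8) follows.

The choice $v=\phi$ gives the first part of (2.9). After rescaling the ball to unit radius, $\nabla\phi$ therefore converges weakly to $\nabla\Psi$ along any sequence of such configurations. Also $\limsup\|\nabla\phi\|^2\le\mu=\|\nabla\Psi\|^2$ in these units, so the convergence is strong.

Now take $\varphi=\frac12R^{2\kappa-1}\operatorname{dist}(\cdot,B(z,R))$ and $w=e^\varphi\phi$. By (2.5) we have $\|w\nabla\varphi\|^2\le\frac14\mathcal E(w)$ and $\|w\|^2\le1+R^{2-4\kappa}\mathcal E(w)$. Hence (2.2) gives $\mathcal E(w)\le2\lambda$ and $\|w\|\le2$. This proves the decay in (2.10). It also gives $\int\phi\le\|w\|\,\|e^{-\varphi}\|\lesssim R^{d/2}$. ∎

By (2.8), a configuration with a center satisfies $\lambda\gtrsim R^{-2}$, so (2.4) applies to it. Its second eigenvalue is at least $(\mu_2-o(1))R^{-2}$.

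### 2.3. Level sets

We say that a cell has *level $h$* if $h\le\phi_j\le C_0h$.

**Lemma 2.5.** *A confined configuration satisfies, for $h>0$ and $1\le\rho\le R$,*
$$\sum_j\omega_j\phi_j\lesssim R^{d-1}g,\qquad \|\nabla\phi\|^2_{\{\phi<h\}}\lesssim R^{d-1}gh, \tag{2.11}$$
$$\#\{j\in\mathcal A_\rho:\phi_j\ge h\}\lesssim\rho^{d+2}R^{d-1}g/h. \tag{2.12}$$
*If $g/R\le h\le R^{1/2}g$, then at least $cR^{d-1}$ cells have level $h$.*

*Proof.* Integrating the eigenvalue equation gives $\int V\phi=\lambda\int\phi$. Testing it with $v=\min(\phi,h)$ gives $\mathcal E(v)\le h\lambda\int\phi$. Together with (2.10) this proves (2.11). Since $\|v\|_{q_j}\gtrsim h$ whenever $\phi_j\ge h$, estimate (2.12) follows from (2.3).

By (2.9), all but $o(R^d)$ cells of $B(z,R/2)$ satisfy $\phi_j\ge cR^{-d/2}>h$. Such cells lie in at least $cR^{d-1}$ different rows parallel to $e_1$. Each of these rows also contains a cell with $\phi_j<h$, by (2.10). Neighboring values differ by a factor of at most $C_0$, so each row contains a cell of level $h$. ∎

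## 3. Coarse Slope of the Lifshitz Tail

In this section we compute the increments of $\log F$ over windows of length $\sigma\operatorname{plog}$. We first show that $\phi$ is small on all obstacles.

### 3.1. Adding and removing obstacles

**Lemma 3.1.** *For admissible $t$, integers $1\le\rho\le R$ and $h>0$,*
$$\mathbb P(\lambda\le t\text{ and some cell outside }\mathcal A_{2\rho}\text{ has level }h)\le\Lambda^de^{-\nu\rho^d}F(t+C\rho^dh^2).$$

*Proof.* Let $j$ be such a cell, and let $Q$ be the cube of cells $i$ with $|i-j|_\infty\le\rho$. It is empty, and $\phi\lesssim h$ on $Q$ by Harnack's inequality. Filling $Q$ with obstacles thus raises $\lambda$ by at most $C\rho^dh^2$. The event that the filled configuration has energy at most $t+C\rho^dh^2$ is independent of $\omega|_Q$. By monotonicity, its probability is at most $F(t+C\rho^dh^2)$. We multiply by the probability that $Q$ is empty and sum over $j$. ∎

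Put $P=\lceil L\rceil^{2d+4}$. A confined configuration is *clean* if $\phi_j\le Pg$ for every obstacle $j$.

**Lemma 3.2.** *For admissible $t$, the configuration is clean with $\mathbb P_t$-probability $1-o(1)$. A clean configuration has no obstacle that meets $B(z,R/2)$, and it satisfies*
$$\|\nabla\phi\|_\infty\lesssim Pg,\qquad \int V\phi^2\lesssim PR^{-3},\qquad \phi\gtrsim R^{-d/2}\ \text{ on } B(z,R/2). \tag{3.1}$$

*Proof.* Take $\rho=\lceil L\rceil$ and $h=\rho^{d+3}g$. In a confined configuration, at least $cR^{d-1}$ cells have level $h$. By (2.12), at most $CR^{d-1}/\rho$ of them lie in $\mathcal A_{2\rho}$. Lemmata 2.3 and 3.1 therefore give, for all admissible $t$,
$$F(t)\le2\Lambda^de^{-\nu\rho^d}F(t+C\rho^{3d+6}g^2).$$
Removing an obstacle with $\phi_j>Pg$ lowers $\lambda$ by at least $bP^2g^2$, which exceeds $C\rho^{3d+6}g^2$. Hence the probability that $\lambda\le t$ and such an obstacle exists is at most
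$$p^{-1}\Lambda^dF(t-bP^2g^2)\lesssim\Lambda^{2d}e^{-\nu L^2}F(t)=o(F(t)).$$

Now let $\omega$ be clean. We apply the classical maximum principle argument (see [Spe81]) to $G=|\nabla\phi|^2+2\lambda\phi^2$. On the closed obstacles, $G\lesssim P^2g^2$. Elsewhere $\Delta G\ge2\lambda(|\nabla\phi|^2-2\lambda\phi^2)$, so at a maximum located there we have $G\le4\lambda\|\phi\|_\infty^2\lesssim g^2$. This proves the gradient bound. The second bound in (3.1) follows from (2.11).

Suppose that $|\phi-\Psi|=\delta R^{-d/2}$ at some point. By the gradient bound, at least half of this difference persists on a ball of radius $c\delta R/P$. Then (2.9) gives $\delta^{d+2}\lesssim P^dR^{-\kappa}=o(1)$. Hence $\phi\gtrsim R^{-d/2}\gg Pg$ on $B(z,R/2)$, which also excludes obstacles there. ∎

### 3.2. Shifting a column

Put $\ell=P^4$ and $S=\nu\ell^{d-1}$, so that $S\sigma=\gamma\ell^{d-1}$.

**Proposition 3.3.** *Let $0<\delta<1$. For large $R$ and admissible $t$,*
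$$F\big(t+(1-\delta)S\sigma\big)\le e^{(1+\delta)S}F(t),\qquad F\big(t-(1+\delta)S\sigma\big)\le e^{-(1-\delta)S}F(t). \tag{3.2}$$

*Proof. Step 1: the modified configuration.* Fix $\varsigma\in\{1,-1\}$. A *column* $Z$ consists of $\lceil3R\rceil$ consecutive layers in direction $e_1$, each a cube of $\ell^{d-1}$ cells. We define $\omega^Z$ by moving the content of $Z$ by $\varsigma e_1$ and keeping all other cells.

For $\varsigma=1$, the last layer is discarded and the first layer is left empty. Then $\omega^Z$ has the law $\mathbb P$ conditioned on an empty first layer, an event of probability $e^{-S}$. For $\varsigma=-1$, the first layer is discarded and the last layer is sampled afresh. Then $\omega^Z$ has the law $\mathbb P$ and is independent of the first layer of $\omega$. In both cases, for every $t'$,
$$\mathbb P\big(\text{the first layer of $Z$ is empty in $\omega$, and }\lambda(\omega^Z)\le t'\big)\le e^{\varsigma S}F(t').$$
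We claim that every clean $\omega$ has a column with empty first layer such that
$$\lambda(\omega^Z)\le\lambda(\omega)+(-\varsigma+o(1))S\sigma. \tag{3.3}$$
There are $\Lambda^d$ columns, so the claim and Lemma 3.2 give $F(t)\le2\Lambda^de^{\varsigma S}F(t-\varsigma S\sigma+\delta S\sigma)$. Since $\log\Lambda=o(S)$, both inequalities in (3.2) follow by shifting $t$.

*Step 2: a test function.* Let $\omega$ be clean with center $z=0$, and write $x=(x_1,x')$. Set
$$\psi=\phi(\cdot-\varsigma e_1),\qquad \tilde V=V(\cdot-\varsigma e_1),\qquad f=\psi-\phi,\qquad \tau=P^3g.$$
For $y\in\mathbb Z^{d-1}$ with $|y|\le R/4$, consider the column $Z_y=[0,\lceil3R\rceil)\times A_y$, where $A_y=y+[0,\ell)^{d-1}$. We use three smooth cut-offs with values in $[0,1]$:

- $\chi_y(x')$ equals $1$ on $A_y$, is supported within distance $P^2$ of $A_y$, and satisfies $|\nabla\chi_y|\lesssim P^{-2}$.
- $\vartheta_1$ equals $1$ on $[1/4,2]$ and is supported in $[0,3]$.
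- $\zeta$ equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$.

Put $\chi(x)=\chi_y(x')\,\vartheta_1(x_1/R)\,\zeta(\phi(x)/\tau)$.

By Lemma 3.2, $V$, $\tilde V$ and $\chi$ vanish where $0\le x_1\le R/4$ and $x'\in\operatorname{supp}\chi_y$. In particular the first layer of $Z_y$ is empty. By (2.10), all contributions from $x_1\ge2R$ below are $O(e^{-cR^\kappa})$, and we omit them. Wherever $V\ne\tilde V$, we have $\phi<\tau$ and hence $\zeta(\phi/\tau)=1$.

Let $Q_y$ be the value at $\phi+\chi f$ of the quadratic form of $H(\omega^{Z_y})-\lambda$. Since $(H-\lambda)\phi=0$ and $(H-\lambda)f=(V-\tilde V)\psi$, we have
$$Q_y=\|f\nabla\chi\|^2+\int\chi^2(V-\tilde V)\psi f+\int_{Z_y}(\tilde V-V)(\phi+\chi f)^2.$$
Inside $Z_y$, the last two integrands add up to $(\tilde V-V)\phi\psi$. Therefore
$$Q_y=\int_{Z_y}(\tilde V-V)\phi\psi+\|f\nabla\chi\|^2+\int_{Z_y^c}\chi^2(V-\tilde V)\psi f. \tag{3.4}$$
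Moreover $|f|\lesssim Pg$, so $\|\chi f\|^2\lesssim R\ell^{d-1}P^2g^2=o(1)$. For (3.3) it suffices to find $y$ with $Q_y\le(-\varsigma+o(1))\gamma\ell^{d-1}$.

*Step 3: averaging over columns.* We have
$$\sum_y\chi_y^2\lesssim\ell^{d-1},\qquad \sum_y|\nabla\chi_y|^2\lesssim\ell^{d-1}P^{-4},\qquad \sum_y\mathbf 1_{\operatorname{supp}\chi_y\setminus A_y}\lesssim\ell^{d-1}P^{-2}.$$
Writing $f$ as an integral of $\partial_1\phi$ and using (3.1), we get $\|f\|_{\{\phi<2\tau\}}\le\|\nabla\phi\|_{\{\phi<3\tau\}}$. Hence, by (2.11),
$$\sum_y\|f\nabla\chi\|^2\lesssim\ell^{d-1}\big(P^{-4}+\tau^{-2}P^2g^2\big)R^{d-1}g\tau\lesssim\ell^{d-1}R^{-3}/P.$$
Since $\psi\asymp\phi$, estimate (3.1) gives $\int|V-\tilde V|\phi^2\lesssim PR^{-3}$. So the last terms in (3.4) also sum, in absolute value, to $O(\ell^{d-1}R^{-3}/P)$.

Fix a smooth nonzero $\vartheta\ge0$ supported in $\{|x'|\le1/4\}$, and put $\Theta(x)=\vartheta_1(x_1/R)\vartheta(x'/R)$. We have $\sum_y\vartheta(y/R)\mathbf 1_{A_y}(x')=\ell^{d-1}\big(\vartheta(x'/R)+O(\ell/R)\big)$. It follows that
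$$\sum_y\vartheta(y/R)\,Q_y=\ell^{d-1}\Big(\int\Theta(\tilde V-V)\phi\psi+o(R^{-3})\Big). \tag{3.5}$$

*Step 4: the main term.* The equations for $\phi$ and $\psi$ give $(\tilde V-V)\phi\psi=\phi\Delta f-f\Delta\phi$. By (2.9), $\|f+\varsigma\partial_1\Psi\|=o(R^{-1})$. Integration by parts thus yields
$$\int\Theta(\tilde V-V)\phi\psi=\int f\,(2\nabla\Theta\cdot\nabla\phi+\phi\Delta\Theta)=-\varsigma\int_{B_R}\partial_1\Psi\,\big(\Delta(\Theta\Psi)-\Theta\Delta\Psi\big)+o(R^{-3}).$$
In $B_R$, the function $\partial_1\Psi$ solves the same equation as $\Psi$. By Green's formula, the last integral equals
$$\int_{\partial B_R}\Theta\,n_1|\nabla\Psi|^2=\gamma\int\vartheta(x'/R)\,dx'\asymp R^{-3},$$
where $n$ is the outer normal. Finally, $\sum_y\vartheta(y/R)=(1+o(1))\int\vartheta(x'/R)\,dx'$. By (3.5), a weighted average of the $Q_y$ equals $(-\varsigma+o(1))\gamma\ell^{d-1}$. This proves (3.3). ∎

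## 4. Ratio Limit for the Lifshitz Tail

Proposition 3.3 says that $\log F$ has slope $1/\sigma$ on average. We now prove the same on the scale $\sigma$, by resampling cells on which $\phi$ is much smaller than $g$.

### 4.1. Local perturbations

**Lemma 4.1.** *Let $\omega$ and $\omega'$ be confined with a common center, and let them differ exactly on a set $T$ of cells. Mark objects belonging to $\omega'$ by a prime, and put $W=V'-V$. Let $\phi+v$, with $v\perp\phi$, be a multiple of $\phi'$. Then $\|v\|=o(1)$ and*
$$\mathcal E'(w)-\lambda'\|w\|^2\gtrsim\mathcal E'(w)\qquad\text{for all } w\perp\phi, \tag{4.1}$$
$$\mathcal E'(v)^{1/2}\lesssim L\sum_{j\in T}\phi_j,\qquad \lambda'-\lambda=(W\phi,\phi+v). \tag{4.2}$$
*If $T=\{j\}$, then $L^{-3}\phi_j\le\phi'_j\le L^3\phi_j$.*

*Proof.* Both ground states are within $o(1)$ of $\Psi$, so $\|v\|=o(1)$. For $w\perp\phi$ we have $|(w,\Psi)|=o(1)\|w\|$, and (2.8) for $\omega'$ gives (4.1). The correction $v$ solves
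$$(H'-\lambda')v=(\lambda'-\lambda-W)\phi. \tag{4.3}$$
Testing with $\phi$ gives the identity in (4.2). Testing with $v$ and using (4.1) and (2.4) gives $\mathcal E'(v)\lesssim L\,\mathcal E'(v)^{1/2}\sum_{j\in T}\phi_j$. For $T=\{j\}$ we obtain $\|v\|_{q_j}\lesssim L^2\phi_j$, hence $\phi'_j\le L^3\phi_j$. The reverse bound follows by symmetry. ∎

### 4.2. Free cells

Put
$$\rho=\lceil S\rceil,\qquad h=\rho^{-d}g,\qquad \iota_\pm=L^{\pm23}h^2.$$
Since $S\gtrsim L^{32}$, we have $\iota_+=o(\sigma)$. Also $\sigma/\iota_-\le\operatorname{plog}$.

**Lemma 4.2.** *Let $t$ be admissible and $1\le M\le\operatorname{plog}$. On an enlarged probability space there are a $\sigma$-field $\mathcal F$ and a random set $\mathcal S$ of cells with the following properties.*

1. *The set $\mathcal S$ and the values of $\omega$ outside $\mathcal S$ are $\mathcal F$-measurable. Given $\mathcal F$, the $\omega_j$ with $j\in\mathcal S$ are independent with their original law.*
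2. *With $\mathbb P_t$-probability $1-o(1)$, we have $|\mathcal S|\ge M$, and there are numbers $\lambda_*$ and $I_j\in[\iota_-,\iota_+]$ such that every $\omega'$ agreeing with $\omega$ outside $\mathcal S$ satisfies*
$$\Big|\lambda(\omega')-\lambda_*-\sum_{j\in\mathcal S}I_j\omega'_j\Big|\le\iota_-. \tag{4.4}$$

*Proof. Step 1: construction.* Let $J$ contain each cell with probability $\eta=LMR^{1-d}$, independently of each other and of $\omega$. For a set $T$, let $\omega^T$ be $\omega$ with the cells of $T$ emptied, and let $\phi^T$ be its ground state. Write $\mathcal A=\mathcal A_{3\rho}$ and define
$$\mathcal S=\{j\in J\cap\mathcal A(\omega^J):L^{-4}h\le\phi_j^J\le L^4h\}.$$
This set depends only on $J$ and on $\omega$ outside $J$. Property 1 therefore holds for the $\sigma$-field generated by $J$, $\mathcal S$ and $\omega$ outside $\mathcal S$.

*Step 2: candidates.* Proposition 3.3 gives $F(t+\sigma)\le e^{2S}F(t)$, and $\rho^dh^2=o(\sigma)$. By Lemmata 2.3 and 3.1, with $\mathbb P_t$-probability $1-o(1)$ the configuration is confined and all cells of level $h$ lie in $\mathcal A_{2\rho}$. Fix such an $\omega$.

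By Lemma 2.5, there is a set $\mathcal W$ of $\lceil cR^{d-1}\rceil$ cells $j$ with $\phi_j\asymp h$, each having an obstacle $a(j)\ne j$ with $|a(j)-j|_\infty\le3\rho$. (If a cell of level $h$ is itself an obstacle, we use its neighbor.) By (2.12), the set
$$\mathcal W^+=\{j\in\mathcal A(\omega):L^{-8}h\le\phi_j\le L^8h\}$$
has at most $R^{d-1}\operatorname{plog}$ elements. With probability $1-o(1)$ in $J$, we have $M\le|J\cap\mathcal W|$ and $|J\cap\mathcal W^+|\le\operatorname{plog}$. With the same probability, no $j\in J\cap\mathcal W$ has $a(j)\in J$, because $\eta^2|\mathcal W|=o(1)$.

*Step 3: emptying $J$ hardly changes the levels.* Call a set $T$ *benign* if $\omega^T$ has a center and $\sum_{i\in T}\omega_i\phi_i\le L^2Mg$. Subsets of benign sets are benign. The configuration $\omega^J$ is i.i.d. with parameter $p+O(\eta)$, and $\lambda(\omega^J)\le\lambda(\omega)$. By Lemma 2.3, (2.11) and Markov's inequality, $J$ is benign with $\mathbb P_t$-probability $1-o(1)$.

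For benign $T$, let $v^T$ be the correction from Lemma 4.1 for the pair $\omega,\omega^T$. Call $(j,T)$ *bad* if $T$ is benign, $j\in\mathcal A(\omega^T)$ and $\|v^T\|_{q_j}>L^{-9}h$. By (4.2) and (2.3), each $T$ belongs to at most $\operatorname{plog}$ bad pairs. Averaging over $J$ alone,
$$\mathbb E\,\#\{j\in J:(j,J\setminus\{j\})\text{ is bad}\}=\frac{\eta}{1-\eta}\,\mathbb E\,\#\{j\notin J:(j,J)\text{ is bad}\}\le\eta\operatorname{plog}=o(1).$$
We may thus assume that $J$ is benign and that no $j\in J$ has $(j,J\setminus\{j\})$ bad. For every $j\in J\cap\mathcal A(\omega^J)$ we then have
$$\big|(1+o(1))\phi_j^{J\setminus\{j\}}-\phi_j\big|\le L^{-9}h.$$
By Lemma 4.1, $\phi_j^{J\setminus\{j\}}$ and $\phi^J_j$ differ by a factor of at most $L^3$. Consequently
$$J\cap\mathcal W\subset\mathcal S\subset J\cap\mathcal W^+,\qquad M\le|\mathcal S|\le\operatorname{plog}.$$

*Step 4: weak interaction.* Consider $j\in\mathcal W^+$ such that $\omega$ has a common center with the configuration obtained by flipping $\omega_j$. Let $v_j$ be the corresponding correction. By (4.2) and (2.4), $\mathcal E(v_j)\le h^2\operatorname{plog}$, for the energy of either configuration. By (2.3), at most $R^{1/2}\operatorname{plog}$ cells $i\in\mathcal W^+$ satisfy $\|v_j\|_{q_i}>R^{-1/4}h$.

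The expected number of such pairs $i\ne j$ inside $J$ is at most $\eta^2R^{d-1/2}\operatorname{plog}=o(1)$. A center of $\omega^J$ is a center of every configuration obtained from $\omega$ by flips in $\mathcal S$. These configurations are confined, since the flips raise $\lambda$ by at most $h^2\operatorname{plog}$. So we may assume
$$\|v_j\|_{q_i}\le R^{-1/4}h\qquad\text{for all distinct } i,j\in\mathcal S. \tag{4.5}$$

*Step 5: additivity.* For $T\subset\mathcal S$, let $H_T,\mathcal E_T,\lambda_T,W_T,v_T$ belong to the configuration with the cells of $T$ flipped. We abbreviate the index $\{j\}$ to $j$. Put $w=v_T-\sum_{j\in T}v_j$, which is orthogonal to $\phi$. By (4.3),
$$(H_T-\lambda_T)w=\mathrm{const}\cdot\phi-\sum_{j\in T}(W_T-W_j)v_j+\sum_{j\in T}(\lambda_T-\lambda_j)v_j.$$
By (4.2) and (2.4), $|\lambda_T-\lambda_j|\le h^2\operatorname{plog}$. Since all energies are $\gtrsim R^{-2}$, we also have $\|v_j\|\le Rh\operatorname{plog}$ and $\|w\|\lesssim R\,\mathcal E_T(w)^{1/2}$. Testing with $w$ and using (4.1), (4.5) and (2.4) gives
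$$\mathcal E_T(w)^{1/2}\le(R^{-1/4}+R^2h^2)\,h\operatorname{plog}\le R^{-1/4}h\operatorname{plog}.$$
Hence $\|v_T-v_j\|_{q_j}\le R^{-1/4}h\operatorname{plog}$ for $j\in T$. The identity in (4.2) now yields
$$\Big|\lambda_T-\lambda-\sum_{j\in T}(\lambda_j-\lambda)\Big|\le R^{-1/4}h^2\operatorname{plog}\le\iota_-.$$
This is (4.4) with $I_j=|\lambda_j-\lambda|$. By the Rayleigh principle, $I_j$ is at least $b\phi_j^2$ computed with the obstacle at $j$ present, and at most $b\phi_j^2$ computed with it absent. Lemma 4.1 and $j\in\mathcal W^+$ give $bL^{-22}h^2\le I_j\le bL^{22}h^2$. ∎

### 4.3. The ratio limit

**Theorem 4.3** (Ratio limit). *For every $s\in\mathbb R$, uniformly in admissible $t$,*
$$\frac{F(t+s\sigma)}{F(t)}\longrightarrow e^s\qquad\text{as } R\to\infty.$$

*Proof.* Apply Lemma 4.2 with
$$n=\lceil LS(\sigma/\iota_-)^2\rceil,\qquad M=n^2\iota_+/\iota_-.$$
The event $\mathcal G$ in property 2 is $\mathcal F$-measurable. On each atom of $\mathcal F$ contained in $\mathcal G$, fix one choice of $\lambda_*$ and $(I_j)$. By the pigeonhole principle, $n$ of the $I_j$ lie in one interval $[I,I+\iota_-/n]$ with $I\in[\iota_-,\iota_+]$. Fix such $n$ cells, and condition on all other cells as well.

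The number $k$ of obstacles among the $n$ cells is then binomial, with weights $\pi_k=\binom nk(1-p)^kp^{n-k}$. The energy $\lambda$ is within $2\iota_-$ of $\mathrm{const}+Ik$. Let $m=\lfloor s\sigma/I\rfloor$. If some configuration with $k$ obstacles has $\lambda\le t$, then all those with $k+m$ obstacles have $\lambda\le t+s\sigma+4\iota_-$. With $\pi_i=0$ outside $[0,n]$, we conclude that for every real $s$,
$$\frac{F(t+s\sigma+4\iota_-)}{F(t)}\ge\mathbb E_t\Big[\mathbf 1_{\mathcal G}\,\frac{\pi_{k+m}}{\pi_k}\Big]. \tag{4.6}$$

Consider the slopes
$$\theta_k=\frac\sigma I\log\frac{\pi_{k+1}}{\pi_k}=\frac\sigma I\log\frac{(1-p)(n-k)}{p(k+1)},$$
which decrease in $k$ from a large positive value to $-\infty$. Since $I=o(\sigma)$, they pass through $[-3,3]$ at $k=(1-p+o(1))n$. Within $2S\sigma/I$ steps of this range they change by $O(S\sigma^2/(I^2n))=o(1)$.

Fix $0<\delta<1/5$. If $\theta_k\ge1+5\delta$, monotonicity and the last observation show that the next $2S\sigma/I$ slopes are at least $1+4\delta$. We take $s=(1-\delta)S-1$ in (4.6) and use the first inequality in (3.2). This gives
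$$\mathbb P_t(\mathcal G,\ \theta_k\ge1+5\delta)\lesssim e^{(1+\delta)S-(1+4\delta)(1-\delta)S}=o(1).$$
If $\theta_k\le1-5\delta$, the preceding $2S\sigma/I$ slopes are at most $1-4\delta$. We take $s=-(1+\delta)S-1$ and use the second inequality in (3.2). This gives
$$\mathbb P_t(\mathcal G,\ \theta_k\le1-5\delta)\lesssim e^{-(1-\delta)S+(1-4\delta)(1+\delta)S}=o(1).$$

Thus $\theta_k\to1$ in $\mathbb P_t$-probability. For fixed $s$, it follows that $\pi_{k+m}/\pi_k\to e^s$ in $\mathbb P_t$-probability. Since $\iota_-=o(\sigma)$, inequality (4.6) implies $\liminf F(t+s\sigma)/F(t)\ge e^s$ for every $s$. Applying this at $t+s\sigma$, with $-s$ in place of $s$, gives the matching upper bound. ∎

## 5. Eigenvalue Statistics and Quantitative Localization

We return to the torus $\mathbb T_N$, the rescaled version of $D$. The eigenstates $u_k$ are normalized in $L^2$. "With high probability" means with probability tending to one as $\varepsilon\to0$.

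### 5.1. Poisson statistics

Let $\Gamma_1<\Gamma_2<\dots$ be the points of a Poisson process of unit intensity on $(0,\infty)$. Let $Y_1,Y_2,\dots$ be independent uniform points of $D$, independent of this process.

**Theorem 5.1** (Poisson statistics). *Under Assumption 2.1 there are deterministic numbers $E_\varepsilon=\alpha+(1+o(1))\mu(\varepsilon R_\varepsilon)^{-2}$ and random points $z_k\in D$ such that, for every fixed $k_0$,*
$$\Big(\frac{E^k-E_\varepsilon}{\sigma_\varepsilon},\,z_k\Big)_{k\le k_0}\longrightarrow(\log\Gamma_k,\,Y_k)_{k\le k_0}\qquad\text{in distribution.}$$
*Moreover, for a suitable choice of sign, the $L^2$-distance between $u_k$ and the normalized Dirichlet ground state of $B(z_k,\varepsilon R_\varepsilon)$ tends to zero in probability.*

*Proof. Step 1: independent boxes.* Let $\Lambda=\lfloor R_\varepsilon^{d+5}\rfloor$, and pack $n=\lfloor N/\Lambda\rfloor^d$ disjoint cubes $C_i$ of side $\Lambda$ into $\mathbb T_N$ in a regular array. Let $X_i$ be the ground state energy of $C_i$ with periodic boundary conditions. The $X_i$ are independent with distribution function $F$. Define
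$$t_N=\inf\{t:nF(t)\ge1\},\qquad E_\varepsilon=\alpha+\varepsilon^{-2}t_N.$$
Lemma 2.3 with $R=(1\pm\delta)R_\varepsilon$, for arbitrarily small $\delta$, shows that $t_N=(1+o(1))\mu R_\varepsilon^{-2}$. From now on let $R=(\mu/t_N)^{1/2}$. Then $\sigma=(1+o(1))\varepsilon^2\sigma_\varepsilon$.

We have $nF(t_N-\delta\sigma)<1\le nF(t_N)$ for all $\delta>0$. Theorem 4.3 therefore gives
$$nF(t_N+s\sigma)\to e^s\qquad(s\in\mathbb R). \tag{5.1}$$
Let $X_{(1)}\le X_{(2)}\le\dots$ be the order statistics, with ties broken at random. By (5.1) and the Poisson approximation of the binomial law, the variables $(X_{(k)}-t_N)/\sigma$ converge jointly to $\log\Gamma_k$. By exchangeability, the rescaled positions of the corresponding cubes converge to the independent points $Y_k$.

*Step 2: approximate eigenfunctions.* Fix $s$ and put $t=t_N+s\sigma$. By Lemma 2.3 and (5.1), with high probability every cube with $X_i\le t$ has a center $x_i$. We may require $B(x_i,2R)\subset C_i$. Indeed, the law of the periodic configuration is translation invariant, so this requirement excludes only a fraction $O(R/\Lambda)$ of the probability.

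Multiply the ground state of $C_i$ by a smooth cut-off that equals $1$ on $B(x_i,R_+)$ and is supported in $B(x_i,R_++1)$. By (2.9) and (2.10), the resulting functions $f_i$ on $\mathbb T_N$ satisfy
$$\|(H-X_i)f_i\|\lesssim e^{-cR^\kappa},\qquad \|f_i-\Psi\|=o(1), \tag{5.2}$$
where $\Psi$ is centered at $x_i$. Their supports are disjoint. The min–max principle gives $\lambda_k\le X_{(k)}+Ce^{-cR^\kappa}$ whenever $X_{(k)}\le t$.

*Step 3: lower bounds.* Let $\Lambda_0=\lfloor R^{d+3}\rfloor$. Choose smooth functions $\chi_a$ with $\sum_a\chi_a^2=1$ and $\sum_a|\nabla\chi_a|^2\lesssim\Lambda_0^{-2}$ as follows. One function is supported in each $C_i$. The others are supported in $O(n(\Lambda/\Lambda_0)^{d-1})$ small cubes of side $\Lambda_0$, which cover a neighborhood of the faces of the $C_i$ and of the leftover strips.

At least $c(\Lambda/\Lambda_0)^d$ disjoint small cubes fit into $\mathbb T_\Lambda$. By independence, a small cube has Dirichlet energy at most $t$ with probability $O((\Lambda_0/\Lambda)^dF(t))$. By (5.1), the expected number of such cubes in the cover is $O(\Lambda_0/\Lambda)=o(1)$. So with high probability there is none.

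The first Dirichlet eigenvalue of $C_i$ is at least $X_i$. If $X_i\le t$, the second one exceeds $t$ by (2.8). We combine these bounds with the localization formula
$$\mathcal E(v)=\sum_a\mathcal E(\chi_av)-\sum_a\|v\nabla\chi_a\|^2.$$
The min–max principle gives $\lambda_k\ge\min(X_{(k)},t)-C\Lambda_0^{-2}$.

*Step 4: conclusion.* Letting $s\to\infty$, we find that with high probability $|\lambda_k-X_{(k)}|\lesssim\Lambda_0^{-2}=o(\sigma/L)$ for all $k\le k_0+1$. Define $z_k=\varepsilon x_i$, where $C_i$ is the cube of $X_{(k)}$. The convergence in distribution follows. The limit points are distinct, so with high probability
$$\lambda_{k+1}-\lambda_k\ge\sigma/L\qquad(k\le k_0). \tag{5.3}$$
By (5.2), (5.3) and the spectral theorem, the rescaled $u_k$ is within $o(1)$ of $\pm f_i$, and hence of $\pm\Psi$. ∎

**Corollary 5.2.** *The limits (1.3) hold. In particular, the first spectral gap is of exact order $\varepsilon^{-2}(\log(1/\varepsilon))^{-1-2/d}$ in probability.*

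*Proof.* The variable $\Gamma_1$ is standard exponential, and $\Gamma_1/\Gamma_2$ is uniform on $(0,1)$. ∎

### 5.2. Exponential decay around one center

**Theorem 5.3** (Single-center localization). *Under Assumption 2.1 there are constants $c,C>0$, depending only on $d,p,b$, and deterministic radii $r_\varepsilon=(1+o(1))R_\varepsilon$ with the following property. For every fixed $k_0$, with high probability,*
$$|||u_k|||_{D\setminus B(z_k,\,\varepsilon(r_\varepsilon+r))}\le Ce^{-cr}\,|||u_k|||_D\qquad\text{for all } k\le k_0\text{ and all } r\ge0.$$

*Proof.* We keep the notation of the previous proof. Fix $k\le k_0$, let $u$ be the rescaled and normalized eigenstate, and put $z=Nz_k$.

*Step 1: defects.* Take an $r_0$-partition of $\mathbb T_N$ with a large constant $r_0$. A *chain* is a sequence of distinct boxes in which consecutive boxes touch. A *defect* is a chain of $n_0=\lceil L^2\rceil$ boxes, at least half of which are empty. We fix $r_0$ such that $2\cdot3^dp^{r_0^d/2}\le e^{-1}$. Then the probability that $m$ disjoint defects start at $m$ given boxes is at most $e^{-mn_0}$.

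Let $\Lambda_1=\Lambda^{d+2}$. With high probability the following two statements hold.

(a) No ball of radius $\Lambda_1$ meets $\lceil R^d\rceil$ disjoint defects.

(b) Every defect that meets $B(z,\Lambda_1)$ also meets $B(z,R_++1)$.

Statement (a) fails with probability at most $N^d(C\Lambda_1^de^{-n_0})^{R^d}$. This is $o(1)$ because $\log N\lesssim R^d$.

For (b), fix $s$ and put $t=t_N+s\sigma$. By (5.2), the ball $B(z,R_++1)$ has Dirichlet energy at most $t$, except on an event whose limiting probability vanishes as $s\to\infty$. For a fixed lattice point, this energy bound has probability at most $F(t)$, and it is independent of the cells that do not meet the ball. Summing over all lattice points bounds the remaining failure probability by
$$CN^dF(t)\Lambda_1^de^{-n_0}\lesssim e^s\Lambda^d\Lambda_1^de^{-L^2}=o(1).$$

Put $r_\varepsilon=R_++C_1n_0$ with a large constant $C_1$, and let $B=B(z,r_\varepsilon)$. By (b), every defect either lies in $B$ or misses $B(z,\Lambda_1)$. Let $\mathcal D$ be the union of the defects of the second kind, and let $\mathcal N$ be its $2\Lambda$-neighborhood. A cell outside all defects belongs to $\mathcal A_{Cn_0}$, since otherwise a straight chain through it would be empty. Hence (2.3) gives
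$$\|v\|^2_{\mathbb T_N\setminus(B\cup\mathcal D)}\le\mathcal E(v)\operatorname{plog}\qquad\text{for all } v\in H^1. \tag{5.4}$$

*Step 2: the weight.* Let $a=c_0$ on $\mathcal A_{3r_0}\setminus\mathcal N$ and $a=0$ elsewhere. By (2.3), we can fix $c_0>0$ such that $\|av\|^2\le\frac14\mathcal E(v)$ for all $v$. Let $\varphi(x)$ be the infimum of $\int a\,ds$ over all curves from $B$ to $x$. Then $|\nabla\varphi|\le a$ almost everywhere, $\varphi=0$ on $B$, and $\varphi$ is locally constant on $\mathcal N$. We claim that
$$\varphi(x)\ge c\,\big(\operatorname{dist}(x,B)-Cn_0\big). \tag{5.5}$$

Consider a curve after its last exit from $B$. Erasing loops from the sequence of boxes it visits gives a chain of $m\gtrsim\operatorname{dist}(x,B)$ boxes. We cut the chain into pieces of $n_0$ boxes, and call a piece *spoiled* if it comes within distance $r_0$ of $\mathcal N$. An unspoiled piece is not a defect, so at least half of its boxes contain an obstacle. In the $r_0$-neighborhood of each such box we have $a=c_0$, and the curve has length at least $r_0$ there. These neighborhoods have bounded overlap. So the integral of $a$ is at least $cn_0$ times the number of unspoiled pieces.

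If $m\le c\Lambda_1$, no piece is spoiled. Otherwise, cover the chain by $O(m/\Lambda_1)$ balls of radius $\Lambda_1/2$. By (a), applied to a maximal disjoint family of defects, each of these balls contains $O(R^d\Lambda^d)$ boxes within distance $r_0$ of $\mathcal N$. The fraction of spoiled pieces is thus $O(n_0R^d\Lambda^d/\Lambda_1)=o(1)$. This proves (5.5).

*Step 3: the weighted estimate.* Let $w=e^\varphi u$. Choose a smooth cut-off $\chi$ that equals $1$ on $\mathcal D$, is supported within distance $\Lambda$ of $\mathcal D$, and satisfies $|\nabla\chi|+|\Delta\chi|\lesssim\Lambda^{-1}$. Near its support, $w$ is locally a constant multiple of $u$. Therefore
$$\|(H-\lambda_k)(\chi w)\|\lesssim\Lambda^{-1}\|w\|_{H^1}.$$
By (5.3), the component of $\chi w$ orthogonal to $u$ has norm $O(L/(\sigma\Lambda))\|w\|_{H^1}=o(1)\|w\|_{H^1}$. The component along $u$ has norm at most $\|\chi u\|\,\|w\|$, which is $o(1)\|w\|$ by Theorem 5.1. We combine this with (5.4) and with $w=u$ on $B$, and obtain
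$$\|w\|^2\le1+o(1)\|w\|^2+\mathcal E(w)\operatorname{plog}.$$
On the other hand, (2.2) gives $\frac34\mathcal E(w)\le\lambda_k\|w\|^2$. Since $\lambda_k\lesssim R^{-2}$, these two inequalities imply $\mathcal E(w)\le2\lambda_k$ and $\|w\|\le2$.

On the set $\{\varphi\ge r\}$, the energy of $u$ is therefore at most $Ce^{-2r}\lambda_k$, and its squared $L^2$-norm is at most $4e^{-2r}$. We insert (5.5), increase $r_\varepsilon$ by $Cn_0$, and scale back to $D$. The $L^2$ bound accounts for the constant $\alpha$ in the energy norm. ∎

**Remark 5.4.** Both length scales in Theorem 5.3 are optimal. By the limiting profile in Theorem 5.1, every ball of radius $(1-\delta)\varepsilon R_\varepsilon$ misses a fraction of the mass that stays bounded away from zero. By Harnack's inequality, $u_1(x)\ge e^{-C(1+|x-y|/\varepsilon)}u_1(y)$ for all $x,y\in D$. So the ground state cannot decay faster than exponentially in units of $\varepsilon$.

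## 6. Conclusion

For the i.i.d. checkerboard in dimension $d\ge2$, the many balls and the stretched exponential bound of [AHP20] can be replaced by one ball of asymptotically optimal radius and by exponential decay at a rate independent of $\varepsilon$. The lowermost eigenvalues and their centers have an explicit joint limit law. Its centering $E_\varepsilon$ is a quantile, of which we determine only the leading order.

Our constants depend on $b=\varepsilon^2(\beta-\alpha)$ through Harnack's inequality. The results therefore do not cover $b\to\infty$, which [AHP20] allows, nor the hard obstacles of [DX20, Szn23]. Extending the ratio limit to these cases remains open.

## References

[Agm82] S. Agmon. *Lectures on exponential decay of solutions of second-order elliptic equations*. Princeton University Press, 1982.

[AHP20] R. Altmann, P. Henning, D. Peterseim. Quantitative Anderson localization of Schrödinger eigenstates under disorder potentials. *Math. Models Methods Appl. Sci.* 30 (2020). arXiv:1803.09950.

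[BDV15] L. Brasco, G. De Philippis, B. Velichkov. Faber–Krahn inequalities in sharp quantitative form. *Duke Math. J.* 164 (2015).

[BiK16] M. Biskup, W. König. Eigenvalue order statistics for random Schrödinger operators with doubly-exponential tails. *Comm. Math. Phys.* 341 (2016).

[BK05] J. Bourgain, C. Kenig. On localization in the continuous Anderson–Bernoulli model in higher dimension. *Invent. Math.* 161 (2005).

[DFSX21] J. Ding, R. Fukushima, R. Sun, C. Xu. Distribution of the random walk conditioned on survival among quenched Bernoulli obstacles. *Ann. Probab.* 49 (2021). arXiv:1910.04449.

[DX20] J. Ding, C. Xu. Localization for random walks among random obstacles in a single Euclidean ball. *Comm. Math. Phys.* 375 (2020). arXiv:1807.08168.

[GK13] F. Germinet, A. Klein. A comprehensive proof of localization for continuous Anderson models with singular random potentials. *J. Eur. Math. Soc.* 15 (2013).

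[GT01] D. Gilbarg, N. Trudinger. *Elliptic partial differential equations of second order*. Springer, 2001.

[Han26] Y. Han. Poisson statistics for one-dimensional Anderson–Bernoulli Schrödinger operators. arXiv:2610.21268.

[LLZ26] L. Li, S. Liu, L. Zhang. Localization near the edge for the lattice Anderson–Bernoulli model on general dimension. arXiv:2609.30209.

[Min96] N. Minami. Local fluctuation of the spectrum of a multidimensional Anderson tight binding model. *Comm. Math. Phys.* 177 (1996).

[Spe81] R. Sperb. *Maximum principles and their applications*. Academic Press, 1981.

[Szn98] A.-S. Sznitman. *Brownian motion, obstacles and random media*. Springer, 1998.

[Szn23] A.-S. Sznitman. On the spectral gap in the Kac–Luttinger model and Bose–Einstein condensation. *Stochastic Process. Appl.* 166 (2023). arXiv:2203.08123.

## Appendix A. Friedrichs-type estimates

*Proof of Lemma 2.2.* Let $Q$ be a box with sides comparable to $\rho$ that contains an obstacle $q$, and let $\bar v$ be the mean of $v$ over $Q$. We have
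$$\|v-\bar v\|_Q^2\lesssim\rho^2\|\nabla v\|_Q^2,\qquad |\bar v|^2\le2\|v\|_q^2+2\|v-\bar v\|_Q^2.$$
Hence $\|v\|_Q^2\lesssim\rho^{d+2}\int_Q(|\nabla v|^2+Vv^2)$. The set $\mathcal A_\rho$ is covered by such boxes with bounded overlap, which proves (2.3).

Assume now $\lambda\gtrsim R^{-2}$, so that $\|v\|^2\lesssim R^2\mathcal E(v)$. On each box $Q$ of an $R$-partition, the inequalities of Hölder and Sobolev give
$$\|v\|^2_{A\cap Q}\le|A|^{1/d}\|v\|^2_{L^{2d/(d-1)}(Q)}\lesssim|A|^{1/d}\big(R\|\nabla v\|_Q^2+R^{-1}\|v\|_Q^2\big).$$
Summing over $Q$ proves the first bound in (2.4).

For the second bound, consider the means of $v$ over the cubes of side $2^i\le R$ concentric with $q_j$. By Poincaré's inequality, consecutive means differ by at most $C2^{i(1-d/2)}\|\nabla v\|\lesssim\|\nabla v\|$. The last mean is at most $CR^{-d/2}\|v\|\lesssim\mathcal E(v)^{1/2}$ in modulus. There are $O(L)$ cubes, so the mean over $q_j$ is $O(L\,\mathcal E(v)^{1/2})$. Poincaré's inequality on $q_j$ completes the proof. ∎
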